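\documentclass[3p,final]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\dd{\mathrm{d}}
\newcommand\ee{\mathrm{e}}
\newcommand\ii{\mathrm{i}}
\newcommand\Id{\mathrm{Id}}
\newcommand\mc{\mathcal}
\newcommand\wt{\widetilde}
\newcommand\wh{\widehat}
\newcommand\Bq{B_{\mathrm{q}}}
\newcommand\Bf{B_{\mathrm{fb}}}
\newcommand\Bc{B_{\mathrm{cl}}}
\newcommand\Bt{B_{\mathrm{th}}}
\newcommand\Kl{K_{\mathrm{loc}}}
\newcommand\Pf{\Phi_{\mathrm{far}}}
\newcommand\tn[1]{\|#1\|_{\mathrm{tr}}}
\newcommand\ins[1]{\|#1\|_{\mathrm{ins}}}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\sgn{sgn}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
{\theoremstyle{remark}\newtheorem{remark}{Remark}}

\begin{document}

\begin{frontmatter}
\title{Monte Carlo simulation of open quantum systems\\ at positive temperature in almost linear time}
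\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the dynamical sign problem can be removed for a finite quantum system coupled to a thermal bosonic bath. Fix a bath at any positive temperature and any coupling strength. We construct a random matrix of trace norm at most one whose mean is within $\varepsilon$ of the reduced density matrix at time $T$, and which takes $T\exp(O(\log^{3/4}(T/\varepsilon)))$ operations to draw. The spectral density may be Ohmic or sub-Ohmic, with an arbitrary H\"older continuous structure added on a bounded range of frequencies. No rate of decay is required of the bath correlation function. The best published bound at positive temperature is quasi-polynomial and needs a piecewise analytic spectral density. The proof shows that the long memory of such a bath is reproduced by measurements and delayed classical feedback. If either the continuity or the Ohmic background is dropped, the driven spin-boson model becomes BQP-hard for a single fixed bath.
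\end{abstract}

\begin{keyword}
open quantum system \sep dynamical sign problem \sep quantum Monte Carlo \sep spin-boson model \sep computational complexity
\end{keyword}
\end{frontmatter}

\section{Introduction}

A small quantum system coupled linearly to harmonic oscillators is the standard model of dissipation and decoherence \cite{Leggett}. The oscillators can be integrated out exactly \cite{FV}, at the price of an interaction between all pairs of times. Monte Carlo evaluation of the resulting expansion meets the dynamical sign problem: the variance grows exponentially, or faster, with the simulation time $T$. The inchworm method \cite{Cohen,Chen} eases this growth by reusing propagators computed on shorter intervals. Cai, Lu and Yang \cite{CLY1} proved that its resummation is exact and recast it as an integro-differential equation. Their later analysis \cite{CLY2} explains how the resummation slows the growth of the error, but it does not give a polynomial cost. Behind these works lies the question of whether long-time dynamics at strong coupling can be computed efficiently at all.

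The published positive answers rely on analyticity of the spectral density, which allows the bath correlation function to be compressed into a few exponentials. Huang et al.\ \cite{Huang} bound the number of exponentials for piecewise analytic densities. For the Ohmic bath at zero temperature, Vilkoviskiy and Abanin \cite{VA} obtain a matrix product representation of polynomial bond dimension. Trowbridge \cite[Theorem 9]{Trowbridge} gives an algorithm of cost $\exp(O(\log^3(T/\varepsilon)))$ for piecewise analytic densities at any temperature, and one of polynomial cost for gapped baths at zero temperature. To our knowledge the former is the best published bound at positive temperature, even for the Ohmic spin-boson model. For general baths, Chen and Liu \cite{ChenLiu} bound the dimension of an effective description, which does not bound the cost of finding it. Indeed, impurity dynamics is BQP-hard when the bath is part of the input \cite{Arunachalam,Jiang,Trowbridge}.

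In this paper we prove that at positive temperature the cost is almost linear in $T$, and that analyticity is not needed. It suffices that the spectral density is positive and has the usual exponential cutoff, and that the susceptibility of the bath is continuous. The coupling may be strong, the system may be driven, and the correlation function may decay arbitrarily slowly. Every sample of our estimator has trace norm at most one, so its variance does not grow with $T$. We also show that neither positivity nor continuity can be omitted, unless quantum computers can be simulated efficiently.

The main idea is to leave the long memory uncompressed and make it classical. A weak measurement of the system, whose outcome is fed back later as a force, produces a retarded self-interaction together with some noise. A thermal bath already contains noise, and we show that this noise suffices to realize the entire tail of the response function in this way. Only a memory of length $O(\sqrt{\log(T/\varepsilon)})$ then has to be treated quantum mechanically.

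Several ingredients have precedents. Parts of the real component of the correlation function are treated as a random field in \cite{Moix,Hartmann,Luo}. Our splitting also removes the tail of the imaginary component, and it keeps every part physical. Measurement and feedback are used to generate instantaneous interactions in \cite{KTM,Seif}. Our basic estimate extends the perturbation bound of \cite{Mascherpa,LiuLu}, and our moment equations are of the hierarchical type introduced in \cite{TK}. Sampling from approximate marginals is taken from \cite{BMS}.

Section \ref{sec:setting} states the main theorem and proves the basic estimate. The bath is split in Section \ref{sec:split}, and the short quantum memory is resummed in Section \ref{sec:resum}. Section \ref{sec:num} gives the algorithm and completes the proof. The hardness result is in Section \ref{sec:hard}, and Section \ref{sec:summary} records what remains open.

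\section{Open quantum systems with a thermal bath}\label{sec:setting}

\subsection{Setting and main theorem}

Consider a system of dimension $d$ and the Hamiltonian
\[
H(t)=H_s(t)\otimes\Id_b+\Id_s\otimes H_b+W_s\otimes W_b,\qquad 0\leqslant t\leqslant T,
\]
where $T\geqslant1$, $H_s$ is piecewise constant and $\|W_s\|\leqslant1$. The bath consists of harmonic oscillators and $W_b$ is linear in their positions. The initial state is $\rho_s(0)\otimes\rho_b$, with $\rho_b$ thermal at inverse temperature $\beta$. We wish to compute the reduced density matrix $\rho_s(T)$. The bath enters only through its correlation function
\begin{equation}\label{eq:B}
B(t)=\int_0^\infty J(\omega)\Big[\coth\frac{\beta\omega}{2}\cos\omega t-\ii\sin\omega t\Big]\dd\omega,
\end{equation}
where $J\geqslant0$ and $\int_0^\infty J(\omega)(1+\omega^{-1})\,\dd\omega<\infty$. We write $B_\infty(t)=\int_0^\infty J(\omega)\ee^{-\ii\omega t}\dd\omega$ for the same function at zero temperature. The coupling strength is contained in $J$, on which we make three hypotheses.
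\begin{enumerate}
\item[(H1)] There are $\alpha,s,\omega_c,\Omega>0$ such that $J(\omega)=J_0(\omega):=\alpha\omega^s\ee^{-\omega/\omega_c}$ for $\omega\geqslant\Omega$.
\item[(H2)] $J(\omega)/\omega$ has a positive lower bound on $(0,\Omega]$.
\item[(H3)] The susceptibility $\chi(z)=\int_0^\infty J(\omega)(\omega-z)^{-1}\dd\omega$ extends continuously from $\im z>0$ to the real axis.
\end{enumerate}
Hypothesis (H3) holds if $B_\infty$ is integrable. By the Plemelj--Privalov theorem it also holds if $J$, extended by zero, is H\"older continuous with any positive exponent. The class therefore contains the Ohmic and sub-Ohmic densities $J_0$, $0<s\leqslant1$, and their sums with any compactly supported H\"older continuous density. It also contains $J_0(\omega)\big(1+\psi(\omega)\sum_ka_k\cos\tau_k\omega\big)$, where $0\leqslant\psi\leqslant1$ is a smooth bump in $(0,\infty)$ and $\sum|a_k|<1$. This bath has echoes at arbitrarily late times $\tau_k$, so the hypotheses imply no rate of decay for $B$.

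We count operations on real numbers. Unit cost is charged for an arithmetic operation, a comparison, an elementary function, a uniform or normal random number, and a value of $B$, $B_\infty$ or one of their derivatives. The size of the problem is
\[
N=T+\int_0^T\|H_s(t)\|\,\dd t+(\text{number of pieces of }H_s),
\]
which is $O(T)$ for a constant Hamiltonian. The trace norm is denoted by $\tn{\cdot}$.

\begin{theorem}\label{thm:main}
Let $0<\beta<\infty$ and let $J$ satisfy (H1)--(H3). There are a constant $C$ and a randomized algorithm, both depending only on $J$ and $\beta$, with the following property. Given $H_s$, $W_s$, $\rho_s(0)$, $T$ and $\varepsilon\in(0,\frac12)$, the algorithm returns a random matrix $\hat\rho$ such that
\[
\tn{\hat\rho}\leqslant1,\qquad \tn{\mathbb E\hat\rho-\rho_s(T)}\leqslant\varepsilon,
\]
and its expected number of operations is at most
\[
d^3N\exp\big(C\log^{3/4}(N/\varepsilon)\big).
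\]
\end{theorem}

Averaging $\lceil\varepsilon^{-2}\rceil$ samples gives any observable of norm one with root mean square error at most $2\varepsilon$. For the spin-boson model the total cost is thus $T\varepsilon^{-2}(T/\varepsilon)^{o(1)}$.

\subsection{Path integrals with measurement and feedback}

Let $E_w$ be the spectral projections of $W_s$. On an interval $I$, give the step function with jump times $t_1<\dots<t_k$ and successive values $w_0,\dots,w_k$ the weight
\[
(-\ii)^kE_{w_k}H_s(t_k)E_{w_{k-1}}\cdots H_s(t_1)E_{w_0}\,\dd t_1\cdots\dd t_k.
\]
This defines a finite matrix-valued measure $\pi_I$. For pairs of paths $\sigma=(\sigma^+,\sigma^-)$ and a matrix $A$, put $\dd\Pi_I(\sigma)A=\dd\pi_I(\sigma^+)\,A\,\dd\pi_I(\sigma^-)^*$. These measures are multiplicative under concatenation of intervals. Write $\sigma^\times=\sigma^+-\sigma^-$ and $\sigma^\circ=\sigma^++\sigma^-$. For a bounded kernel $K$ define
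\begin{equation}\label{eq:Phi}
\Phi_K(\sigma)=-\iint_{u<t}\sigma^\times(t)\big[\re K(t,u)\,\sigma^\times(u)+\ii\im K(t,u)\,\sigma^\circ(u)\big]\dd u\,\dd t,
\qquad
\rho_K=\int\ee^{\Phi_K}\dd\Pi_{[0,T]}\,\rho_s(0).
\end{equation}
The Feynman--Vernon formula \cite{FV} states that $\rho_s(T)=\rho_K$ for $K(t,u)=B(t-u)$.

The total variation of $\Pi_{[0,T]}$ can be exponentially large in $T$, so a uniform approximation of the integrand does not control the integral. We use unitarity instead. Let $\varphi$ denote the standard normal density, in any dimension.

\begin{definition}[Monitored model]
A \emph{monitored model} on $I$ consists of a positive semidefinite kernel $K$, finitely many real functions $m_j$, and a real field $F(t;y)$ depending measurably on $y=(y_j)$. All of them are bounded and piecewise continuous in time. We require that $F(t;y)$ depend only on those $y_j$ for which $m_j$ vanishes after time $t$. We call $j$ a \emph{pointer}, $m_j$ its \emph{profile} and $y_j$ its \emph{outcome}. For a functional $P(\sigma,y)$, let
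\begin{equation}\label{eq:K}
\mc K_y[P]=\int P\,\exp\Big(\Phi_{K+\frac14\sum_jm_j\otimes m_j}-\ii\int_IF\sigma^\times\Big)\prod_j\varphi(y_j-M_j)\,\dd\Pi_I,
\qquad M_j=\frac12\int_Im_j\sigma^\circ.
\end{equation}
\end{definition}

\begin{definition}[Insertion norm]
Fix a measurable set $\mc Y$ of outcomes. For a finite list $\mathbf t$ of times, each carrying a sign, let $\sigma_{\mathbf t}$ be the product of the corresponding values $\sigma^\pm(t)$. Then $\ins P$ is the infimum of $\int\sup_{y\in\mc Y}|c(\mathbf t,y)|\,\dd\zeta(\mathbf t)$ over all representations $P=\int c(\mathbf t,y)\sigma_{\mathbf t}\,\dd\zeta(\mathbf t)$ with a positive measure $\zeta$.
\end{definition}

The insertion norm is submultiplicative, and $\ins{\Phi_K}\leqslant4\iint_{u<t}|K|$.

\begin{lemma}\label{lem:basic}
In a monitored model, for every matrix $A$,
\begin{equation}\label{eq:basic}
\int_{\mc Y}\tn{\mc K_y[P]A}\,\dd y\leqslant\ins P\,\tn A.
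\end{equation}
If $A$ is a density matrix, then $\mc K_y[1]A\geqslant0$, and its trace is a probability density in $y$.

Suppose further that the profiles of a set $\mc J$ of pointers vanish after $t_*$, and that before $t_*$ the field depends on no other pointer. Then the marginal density of $(y_j)_{j\in\mc J}$ is given by the same formula on $I\cap(-\infty,t_*]$, with the product in \eqref{eq:K} restricted to $\mc J$.
\end{lemma}

\begin{proof}
Write $K(t,u)=\langle k_t,k_u\rangle$ in some Hilbert space, and let $X(t)=a(k_t)+a^*(k_t)$ on its Fock space, with vacuum $\Psi_0$. For a step function $\sigma$, the time-ordered exponential $U_\sigma$ of $-\ii\int\sigma X$ is a Weyl operator times a phase, and $\langle U_{\sigma^-}\Psi_0,U_{\sigma^+}\Psi_0\rangle=\ee^{\Phi_K}$. On $L^2(\dd y)$ define the unitary operator
\[
(V_\sigma\psi)(y)=\ee^{-\ii\int F(t;y)\sigma(t)\dd t}\,\psi\Big(y-\int m\sigma\Big).
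\]
The field at time $t$ depends only on coordinates which are not shifted after $t$. Hence $V_\sigma$, like $U_\sigma$, is multiplicative under concatenation of paths. Taking constant paths, $\sum_wE_w\otimes U_w\otimes V_w$ is a unitary propagator. The operator $\mc U=\int\dd\pi_I(\sigma)\otimes U_\sigma\otimes V_\sigma$ is the Dyson series for its perturbation by the bounded Hermitian operator $H_s(t)$, so $\mc U$ is unitary. A factor $\sigma(t)$ in this integral inserts $W_s$ at time $t$, and any number of such factors gives a contraction.

Let $A=|a\rangle\langle b|$ with unit vectors $a,b$. Let $\mc U^\pm$ contain the insertions of $\mathbf t$ with sign $\pm$, and put $\Psi^+=\mc U^+(a\otimes\Psi_0\otimes\sqrt\varphi)$ and $\Psi^-=\mc U^-(b\otimes\Psi_0\otimes\sqrt\varphi)$. The identity
\[
\sqrt{\varphi(y-r)\varphi(y-r')}=\varphi\big(y-\tfrac{r+r'}2\big)\,\ee^{-(r-r')^2/8}
\]
shows that $\mc K_y[\sigma_{\mathbf t}]A$ is the partial trace of $|\Psi^+(y)\rangle\langle\Psi^-(y)|$ over the Fock space. By the Cauchy--Schwarz inequality, the integral of its trace norm is at most $1$. The singular value decomposition of $A$ and integration over $\mathbf t$ give \eqref{eq:basic}. Positivity and normalization follow from the case without insertions.

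Finally, the coordinates in $\mc J$ commute with the evolution after $t_*$, so their law can be computed at time $t_*$. There the other outcomes occur only in factors $\varphi(y_j-M_j)$, which integrate to one.
\end{proof}

Pointers omitted from the product in \eqref{eq:K} will be called \emph{unread}. Their terms $\frac14m_j\otimes m_j$ can be absorbed into $K$, so the marginals again come from monitored models. Taking no pointers and $P=\ee^{\Phi_{K'-K}}-1$, we recover the bound of \cite{Mascherpa,LiuLu}: for positive semidefinite $K$ and any bounded $K'$,
\begin{equation}\label{eq:pert}
\tn{\rho_{K'}-\rho_K}\leqslant\exp\Big(4\iint_{u<t}|K'-K|\Big)-1.
\end{equation}

\section{Splitting of the bath}\label{sec:split}

In Sections \ref{sec:split}--\ref{sec:num} we fix
\[
R=\big\lceil C_0\sqrt{\log(N/\varepsilon)}\,\big\rceil,\qquad h=1/R,
\]
where $C_0\geqslant1$ is large. All other constants depend only on $J$ and $\beta$, and not on $C_0$. A quantity is \emph{negligible} if it is at most $C(NR)^C\ee^{-cR^2}$ with $c>0$. Negligible quantities remain so after multiplication by powers of $N$ and $R$. We choose $C_0$ last, so that $R$ exceeds finitely many constants and the finitely many negligible bounds below are all less than $\varepsilon$ and as small as required.

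Let
\[
G(t)=(2\pi)^{-1/2}\ee^{-t^2/2},\qquad g(t)=\pi^{-1/2}\ee^{-t^2}.
\]
The Poisson summation formula gives, for $w,t,u$ with bounded imaginary parts,
\begin{equation}\label{eq:poisson}
h\sum_{l\in\mathbb Z}G(w-lh)=1+O(\ee^{-R^2}),\qquad
h\sum_{j\in\mathbb Z}g(t-jh)g(u-jh)=G(t-u)\big(1+O(\ee^{-R^2})\big).
\end{equation}
The \emph{spectrum} $\wh K$ of a function $K$ is defined by $K(t)=\int\wh K(\omega)\ee^{-\ii\omega t}\dd\omega$. The kernel $K(t-u)$ is positive semidefinite when $\wh K\geqslant0$. We have $\wh G=\ee^{-\omega^2/2}/(2\pi)$. Put $\Bt=B-B_\infty$. By (H1) and (H2) there is $\gamma>0$ such that
\begin{equation}\label{eq:floor}
\wh\Bt(\omega)=\frac{J(|\omega|)}{\ee^{\beta|\omega|}-1}\geqslant4\gamma\,\wh G(\omega)\qquad\text{for all }\omega\neq0.
\end{equation}
This is the only place where positivity of the temperature is used.

\subsection{The tail of the correlation function}

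The tail of $B_\infty$ need not be integrable. The next lemma shows that it is nevertheless small as a convolution operator, even relative to $G$.

\begin{lemma}\label{lem:tail}
With $R^CT$ operations one can compute numbers $k_l\in\mathbb C$, vanishing unless $2R<lh<2T+8R$, such that
\begin{enumerate}
\item[(i)] $\kappa(\omega)=\sum_lk_l\ee^{\ii\omega lh}$ satisfies $|\kappa(\omega)|\leqslant\gamma/2$ for all real $\omega$;
\item[(ii)] $B_\infty(t)-\sum_lk_lG(t-lh)$ is negligible, uniformly for $5R\leqslant t\leqslant T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J_1=J-J_0$, which is supported in $[0,\Omega]$. The contribution of $J_0$ to $B_\infty$ is $\alpha\Gamma(s+1)(\omega_c^{-1}+\ii t)^{-s-1}$. Therefore
\[
B_\infty(t)=\int\ee^{-zt}\dd\eta(z),\qquad t>0,
\]
where $\eta=\eta_0+\eta_1$, the measure $\eta_0$ is $\alpha\ee^{-\ii\pi(s+1)/2}x^s\ee^{\ii x/\omega_c}\dd x$ on $z=x>0$, and $\eta_1$ is $J_1(\omega)\dd\omega$ on $z=\ii\omega$.

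Let $\Delta_a(t)=(1-t/a)_+$ for $t\geqslant0$ and $\Delta_a(t)=0$ for $t<0$. With $T'=T+4R$, put
\[
\vartheta=2\Delta_{2T'}-\Delta_{T'}-2\Delta_{4R}+\Delta_{2R}.
\]
This trapezoid is supported in $[2R,2T']$ and equals $1$ on $[4R,T']$. We first prove (i) and (ii) for
\begin{equation}\label{eq:kl}
k_l=h\,\vartheta(lh)\,b(lh),\qquad b(t)=\int\ee^{-z^2/2-zt}\dd\eta(z).
\end{equation}
Write $b=b_0+b_1$ according to the two parts of $\eta$.

\emph{Proof of (i).} Since $|b_0(t)|\leqslant Ct^{-s-1}$, the contribution of $b_0$ to $\kappa$ is $O(R^{-s})$. For $\im z>0$,
\[
\wt\chi(z):=\int_0^\infty b_1(t)\ee^{\ii zt}\dd t=-\ii\int_0^\Omega\frac{\ee^{\omega^2/2}J_1(\omega)}{\omega-z}\,\dd\omega.
\]
This function differs from $-\ii\ee^{z^2/2}\int J_1(\omega)(\omega-z)^{-1}\dd\omega$ by an entire function, and both $J$ and $J_0$ satisfy (H3). So $\wt\chi$ is continuous on the closed upper half-plane. It tends to zero at infinity, and is therefore bounded and uniformly continuous. Letting $\im z\downarrow0$, we see that $\int\Delta_a(t)b_1(t)\ee^{\ii\omega t}\dd t$ is the convolution of $\wt\chi$ with a Fej\'er kernel. It converges to $\wt\chi$ uniformly as $a\to\infty$. The four coefficients in $\vartheta$ sum to zero, so
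\[
\kappa_1(\omega):=\int\vartheta(t)b_1(t)\ee^{\ii\omega t}\dd t\longrightarrow0\qquad(R\to\infty),
\]
uniformly in $\omega$ and $T$.

Two integrations by parts give $|\int\vartheta(t)\ee^{\ii\omega t}\dd t|\leqslant2/(R\omega^2)$. Hence $|\kappa_1(\omega)|\leqslant C/(R\omega^2)$ for $|\omega|\geqslant2\Omega$. By Poisson summation, $b_1$ contributes $\sum_{m\in\mathbb Z}\kappa_1(\omega+2\pi mR)$ to $\kappa(\omega)$. It suffices to consider $|\omega|\leqslant\pi R$, where the terms with $m\ne0$ sum to $O(R^{-3})$. Thus $|\kappa|\leqslant\gamma/4$ for large $R$.

\emph{Proof of (ii).} Completing the square gives $G(t-u)\ee^{-z^2/2-zu}=G(t-z-u)\ee^{-zt}$. Hence
\begin{equation}\label{eq:square}
\sum_lk_lG(t-lh)=\int\ee^{-zt}\Big[h\sum_l\vartheta(lh)G(t-z-lh)\Big]\dd\eta(z).
\end{equation}
The bracket is bounded. If $\re z\leqslant R/2$, then $\re(t-z)$ has distance at least $R/2$ from the set where $\vartheta\ne1$, and by \eqref{eq:poisson} the bracket is $1+O(\ee^{-cR^2})$. The remaining $z$ contribute at most $C\int_{R/2}^\infty x^s\ee^{-5Rx}\dd x$, which is negligible. Since $\int|\ee^{-zt}|\,\dd|\eta|\leqslant C$, statement (ii) follows.

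To compute the numbers, replace $b(t)$ in \eqref{eq:kl} by $\sum_{a<q}(-\frac12)^aB_\infty^{(2a)}(t)/a!$ with $q=R^2$. This replaces $\ee^{-z^2/2}$ by its Taylor polynomial. For $t\geqslant2R$ the error is at most
\[
\frac{C}{2^qq!}\Big(\frac{\Gamma(2q+s+1)}{(2R)^{2q+s+1}}+\Omega^{2q}\Big)\leqslant Cq^s4^{-q}.
\]
The sequence $(k_l)$ changes negligibly in $\ell^1$, so (i) and (ii) hold for the computed numbers.
\end{proof}

Put $f_l=\gamma^{-1/2}\im k_l$ and
\begin{equation}\label{eq:cl}
c_l=\gamma\delta_{l0}+\sum_af_{a+l}f_a+\ii\im(k_l-k_{-l}).
\end{equation}
We split $B=\Bq+\Bf+\Bc$ into a quantum part, a feedback part and a classical part:
\begin{align*}
\Bq(t)&=B_\infty(t)+\gamma G(t)-\sum_l(k_l+\overline{k_{-l}})\,G(t-lh),\\
\Bf(t)&=\sum_lc_l\,G(t-lh),\\
\Bc(t)&=\Bt(t)-2\gamma G(t)+\sum_l\Big(\re(k_l+k_{-l})-\sum_af_{a+l}f_a\Big)G(t-lh).
\end{align*}
The first part has spectrum $J1_{\omega>0}+(\gamma-2\re\kappa)\wh G$. By Lemma \ref{lem:tail}(i), the Fourier series of $\re k_l$ and of $\im k_l$ are bounded by $\gamma/2$. So $\wh\Bc-\wh\Bt$ lies between $-\frac{13}4\gamma\wh G$ and $0$. With \eqref{eq:floor} this gives
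\begin{equation}\label{eq:spectra}
0\leqslant\wh\Bq\leqslant J1_{\omega>0}+2\gamma\wh G,\qquad0\leqslant\wh\Bc\leqslant\wh\Bt.
\end{equation}
Thus $\Bq$ is the correlation function of a quantum bath, and by Lemma \ref{lem:tail}(ii) it is negligible on $[5R,T]$. The function $\Bc$ is real and even, so it is the covariance of a real Gaussian process.

\subsection{The classical noise}

Fix $\ell\leqslant1/(16\omega_c)$ with $1/\ell$ an integer. The intervals $b=[u_b,u_b+\ell)$ with $u_b\in\ell\mathbb Z\cap[0,T)$ are called \emph{blocks}.

\begin{lemma}\label{lem:noise}
With $R^CT$ operations one can draw a centered real Gaussian process $\xi$ which is a polynomial of degree less than $R^2$ on each block, and for which $\mathbb E\,\xi(t)\xi(u)-\Bc(t-u)$ is uniformly negligible.
\end{lemma}

\begin{proof}
Let $p=R^2$ and let $\xi_0$ have covariance $\Bc$. Since $\int\ee^{|\omega|/\omega_c}\wh\Bt<\infty$, \eqref{eq:spectra} gives $(\mathbb E|\xi_0^{(p)}(t)|^2)^{1/2}\leqslant Cp!(2\omega_c)^p$. Interpolation of $\xi_0$ at the $p$ points of $(\ell/p)\mathbb Z$ in each block therefore has root mean square error at most $C8^{-p}$. The Lebesgue constant of this interpolation is at most $p2^p$.

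The values at all nodes have the law of $\Sigma^{1/2}Z$, where $Z$ is standard normal and $\Sigma$ is a positive semidefinite Toeplitz matrix of order $O(pT)$. Its entries are obtained by fast Fourier transforms. For $x\geqslant0$,
\[
\sqrt x=\frac2\pi\int_{-\infty}^\infty\frac{x\,\ee^u}{x+\ee^{2u}}\,\dd u.
\]
For $x>0$ the integrand is $\frac12\sqrt x\operatorname{sech}(u-\log\sqrt x)$. Hence the trapezoidal rule with step $1/p$ on $[-p,p]$ has error at most $C(1+x)\ee^{-p}$. We use this rule to approximate $\Sigma^{1/2}Z$ and then interpolate. The result is linear in $Z$, and its error is negligible because $2/\ee<1$. The rule requires the solution of $O(p^2)$ positive definite Toeplitz systems, and such a system of order $m$ is solved with $O(m\log^2m)$ operations \cite{AG}.
\end{proof}

\subsection{Measurement and feedback}

Let $n=\lceil T/R\rceil$. For $i\in\mathbb Z$ define the \emph{window} $I_i$ and the \emph{group} $\mc J_i$ by
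\[
I_i=[(i-1)R,iR)\cap[0,T),\qquad\mc J_i=\{j\in\mathbb Z:(i-\tfrac32)R\leqslant jh<(i-\tfrac12)R\}.
\]
Each group has $R^2$ pointers, and we write $y^{(i)}=(y_j)_{j\in\mc J_i}$. For $j\in\mc J_i$ put
\[
g_j(t)=\sqrt h\,g(t-jh)\,1_{I_{i-1}\cup I_i}(t),\qquad m_j=2\sqrt\gamma\,g_j.
\]
The field is
\begin{equation}\label{eq:F}
F(t;y)=\xi(t)+\sum_jg_j(t)\,(f*y)_j,\qquad(f*y)_j=\sum_lf_l\,y_{j-l}.
\end{equation}
Only the groups $i$ and $i+1$ have profiles which meet $I_i$, and $f_l=0$ unless $lh>2R$. Hence on $I_i$ the field depends only on the groups up to $i-1$, whose profiles have ended by then.

The groups $i\leqslant0$ have zero profiles. The $O(TR+R^2)$ outcomes from these groups which occur in \eqref{eq:F} are drawn in advance as independent standard normal variables. We call them, together with $\xi$, the \emph{initial noise}. For given initial noise we obtain a monitored model on $[0,T)$ with bath $\Bq$, in which the groups $1,\dots,n$ are read and the group $n+1$ is unread. The kernel in the exponent of \eqref{eq:K} is
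\[
\Kl(t,u)=\Bq(t-u)+\gamma\sum_jg_j(t)g_j(u).
\]
Let $\rho(y)=\mc K_y[1]\rho_s(0)$, where $y=(y^{(1)},\dots,y^{(n)})$.

\begin{lemma}\label{lem:feedback}
With the expectation taken over the initial noise, $\tn{\mathbb E\int\rho(y)\,\dd y-\rho_s(T)}$ is negligible.
\end{lemma}

\begin{proof}
Write $F=\xi+\sum_ay_a\psi_a$ with $\psi_a=\sum_jf_{j-a}g_j$. For a fixed path, $y_a$ is integrated against a normal density with mean $M_a=\sqrt\gamma\int g_a\sigma^\circ$ and variance one. This yields the factor
\[
\exp\Big(-\ii M_a\int\psi_a\sigma^\times-\frac12\Big(\int\psi_a\sigma^\times\Big)^2\Big).
\]
The first terms sum to $-\ii\iint\sigma^\times(t)\sigma^\circ(u)\sum_{j,a}(\im k_{j-a})g_j(t)g_a(u)\,\dd u\,\dd t$, and this integrand vanishes unless $u<t$. Comparing with \eqref{eq:Phi} and \eqref{eq:cl}, we find $\mathbb E\int\rho(y)\dd y=\rho_{K'}$ with
\[
K'(t,u)=\Bq(t-u)+\mathbb E\,\xi(t)\xi(u)+\sum_{j,a}c_{j-a}\,g_j(t)g_a(u).
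\]
The numbers $c_l$ are bounded. On $[0,T)$ the indicator in $g_j$ acts only where $|t-jh|\geqslant R/2$, so removing it changes the last sum negligibly. By \eqref{eq:poisson}, the sum is then $\Bf(t-u)$ up to a negligible error. Thus $K'(t,u)-B(t-u)$ is negligible, and \eqref{eq:pert} applies.
\end{proof}

From now on the initial noise is fixed, and all estimates are uniform in it. We take
\[
\mc Y=\{y:|y^{(i)}|\leqslant2R\text{ for }1\leqslant i\leqslant n\},
\]
where $|\cdot|$ is the Euclidean norm.

\begin{lemma}\label{lem:ball}
Under the density $\tr\rho(y)$, the complement of $\mc Y$ has negligible probability.
\end{lemma}

\begin{proof}
For $a\in\mathbb R^{\mc J_i}$ we have $\ins{\sum a_jM_j}\leqslant\sum|a_j|\int|m_j|\leqslant C\sqrt R\,|a|$. Use the marginal density at the end of $I_i$ and integrate over $y^{(i)}$. This gives
\[
\mathbb E\,\ee^{a\cdot y^{(i)}}=\ee^{|a|^2/2}\int\tr\big(\mc K_y[\ee^{\sum a_jM_j}]\rho_s(0)\big)\dd y\leqslant\ee^{|a|^2/2+C\sqrt R|a|},
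\]
where $\mc K_y$ now belongs to the model in which $\mc J_i$ is unread, and we used \eqref{eq:basic}. Average over $a=Z/\sqrt2$ with $Z$ standard normal. Then $\mathbb E\,\ee^{|y^{(i)}|^2/4}\leqslant\ee^{CR}\,\mathbb E\,\ee^{3|Z|^2/8}=\ee^{CR}2^{R^2}$. So $|y^{(i)}|>2R$ has probability at most $\ee^{CR}(2/\ee)^{R^2}$.
\end{proof}

\section{Resummation over time windows}\label{sec:resum}

It remains to evaluate $\rho(y)$. As in the inchworm method, we build the evolution from full propagators over shorter intervals. All arcs of a diagram which lie inside one window are summed into the propagator of that window. The arcs joining different windows are expanded, and we prove that this expansion can be cut off at a small order for all windows at once.

\subsection{Truncation of the arcs between windows}

For a block $b$, an integer $a\geqslant0$ and a sign, let $\mu=(b,a,\pm)$ and
\[
e_\mu(t)=\frac1\ell\Big(\frac{t-u_b}\ell\Big)^a1_b(t),\qquad x_\mu=\int_0^Te_\mu(t)\sigma^\pm(t)\,\dd t.
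\]
Then $\ins{x_\mu}\leqslant1$. We give $x_\mu$ the \emph{weight} $a+1$, and write $|\nu|$ for the total weight of a monomial $x^\nu$. A bounded number of windows carries at most $CR$ variables of each weight. For each constant $D$, the number of monomials of weight at most $DR^2$ in these variables is therefore at most
\begin{equation}\label{eq:count}
\ee^{DR^2/\sqrt R}\prod_{k\geqslant1}\big(1-\ee^{-k/\sqrt R}\big)^{-CR}\leqslant\ee^{(D+C)R^{3/2}}.
\end{equation}
Here we used $-\sum_k\log(1-\ee^{-k\theta})\leqslant\pi^2/(6\theta)$.

For a power series $P=\sum_\nu P_\nu(y)x^\nu$ and $r\in\{1,2\}$, put
\[
[P]_r=\sum_\nu r^{|\nu|}\sup_{y\in\mc Y}|P_\nu(y)|.
\]
Both norms are submultiplicative, and $\ins P\leqslant[P]_1\leqslant[P]_2$.

Since $\varphi(y_j-M_j)=\varphi(y_j)\exp(y_jM_j-M_j^2/2)$, we consider the decomposition
\[
\Phi_{\Kl}+\sum_{i=1}^n\sum_{j\in\mc J_i}\Big(y_jM_j-\frac12M_j^2\Big)=\sum_{i=1}^n(A_i+Q_i)+\Pf.
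\]
Here $A_i$ is the part of $\Phi_{\Kl}$ with $u,t\in I_i$. The term $Q_i$ consists of the part with $t\in I_i$ and $u\in I_{i-5}\cup\dots\cup I_{i-1}$, together with the sum over $\mc J_i$. In the remainder $\Pf$ we have $t-u>5R$ and $\Kl(t,u)=\Bq(t-u)$. Hence $\ins{\Pf}$ is negligible.

\begin{lemma}\label{lem:Q}
$Q_i$ is a power series in the variables of the windows $i-5,\dots,i$, with $[Q_i]_2\leqslant C_1R^2$.
\end{lemma}

\begin{proof}
On a block $b$, the function $g_j$ agrees with an entire function which is bounded by $C\sqrt h\,\ee^{-(u_b-jh)^2/2}$ on the disc $|t-u_b|\leqslant4\ell$. By \eqref{eq:spectra}, $\Bq$ is analytic and bounded by $C$ for $|\im t|\leqslant1/(2\omega_c)$. So on each pair of blocks, $\Kl$ extends to the product of the two discs with a bound $C$.

Expand $\Kl$ in a double Taylor series. The coefficient of $x_\mu x_{\mu'}$ is at most $C4^{-a-a'}$. There are $O(R^2)$ pairs of blocks, so this part of $Q_i$ has norm $O(R^2)$. In the same way, the coefficient of $x_\mu$ in $M_j$ is at most $C\sqrt h\,4^{-a}\ee^{-(u_b-jh)^2/2}$. Hence $\sum_{j\in\mc J_i}[M_j]_2^2\leqslant CR^2h$. By the Cauchy--Schwarz inequality, the coefficient of $x_\mu$ in $\sum_{j\in\mc J_i}y_jM_j$ is at most $CR\,4^{-a}$ on $\mc Y$. Summing over $O(R)$ blocks completes the proof.
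\end{proof}

Let $L=\lceil(3C_1+2)R^2\rceil$, and let $P_i$ consist of the terms of $\ee^{Q_i}$ of weight at most $L$. Then $[P_i-\ee^{Q_i}]_1\leqslant2^{-L}[\ee^{Q_i}]_2$, so
\begin{equation}\label{eq:P}
[P_i]_1\leqslant\ee^{C_1R^2},\qquad[P_i\ee^{-Q_i}-1]_1\leqslant2^{-L}\ee^{2C_1R^2}\leqslant\ee^{-R^2}.
\end{equation}
Dropping $\Pf$ and replacing each $\ee^{Q_i}$ by $P_i$ turns $\rho(y)$ into
\[
\rho^L(y)=\mc K_y\Big[\ee^{-\Pf}\prod_{i=1}^nP_i\ee^{-Q_i}\Big]\rho_s(0).
\]
The truncation is thus an insertion into the exact, unitary evolution. By Lemma \ref{lem:basic},
\begin{equation}\label{eq:trunc}
\int_{\mc Y}\tn{\rho^L(y)-\rho(y)}\,\dd y\leqslant\ee^{\ins{\Pf}}\big(1+\ee^{-R^2}\big)^n-1,
\end{equation}
which is negligible.

\subsection{The recursion and its stability}

For a monomial $x^\nu$ in the variables of $I_i$, define the full propagator
\[
\mc G_i[\nu]=\int x^\nu\exp\Big(A_i-\ii\int_{I_i}F\sigma^\times\Big)\dd\Pi_{I_i}.
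\]
It depends on the earlier outcomes, but not on $y^{(i)}$.

Let $\mc N_i$ be the set of multi-indices on the windows $i-4,\dots,i$ whose weight in the window $i-k$ is at most $(5-k)L$. In particular $\mc N_0=\{0\}$. For a family of matrices $v=(v[\nu])_{\nu\in\mc N_{i-1}}$, put $\|v\|=\max_\nu\tn{v[\nu]}$. For $\nu\in\mc N_i$ define
\begin{equation}\label{eq:T}
(\mc T_iv)[\nu]=\varphi(y^{(i)})\,1_{|y^{(i)}|\leqslant2R}\sum_{|\nu'|\leqslant L}P_{i,\nu'}(y^{(i)})\;\mc G_i\big[(\nu+\nu')_i\big]\;v\big[(\nu+\nu')_{<i}\big].
\end{equation}
The subscripts denote restriction to the window $i$ and to the earlier windows. By the definition of $\mc N_i$ we have $(\nu+\nu')_{<i}\in\mc N_{i-1}$ and $|(\nu+\nu')_i|\leqslant6L$, so the recursion is closed. Start from $v_0[0]=\rho_s(0)$. Since $\Pi$ is multiplicative, induction gives, for $y\in\mc Y$,
\[
(\mc T_i\cdots\mc T_1v_0)[\nu]=\int x^\nu\prod_{l=1}^i\Big(\varphi(y^{(l)})P_l\,\ee^{A_l-\ii\int_{I_l}F\sigma^\times}\Big)\dd\Pi_{I_1\cup\dots\cup I_i}\,\rho_s(0).
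\]
In particular $(\mc T_n\cdots\mc T_1v_0)[0]=\rho^L(y)1_{\mc Y}(y)$.

The next lemma shows that errors made during the recursion are amplified by a factor which does not grow with the number of windows.

\begin{lemma}\label{lem:stable}
There is a constant $C_2$ such that, for $0\leqslant i<k\leqslant n$, all outcomes up to group $i$ and all $v$,
\[
\int\|\mc T_k\cdots\mc T_{i+1}v\|\,\dd y^{(i+1)}\cdots\dd y^{(k)}\leqslant\ee^{C_2R^2}\|v\|.
\]
\end{lemma}

\begin{proof}
Restrict the kernel, the profiles and the field to $I_{i+1}\cup\dots\cup I_k$, and read the groups $i+1,\dots,k$. This is a monitored model; denote its map by $\mc K'_y$. Call the variables of the windows up to $i$ \emph{old}. In the restricted model $Q_l$ is replaced by $Q_l'$, in which the old variables are set to zero, and $\Pf$ is replaced by a part $\Pf'$ of it. Expand in the old variables:
\[
x^\nu\prod_{l=i+1}^kP_l\ee^{-Q_l'}=\sum_{\nu'\in\mc N_i}S_{\nu\nu'}\,x^{\nu'}.
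\]
Iterating \eqref{eq:T} gives
\[
(\mc T_k\cdots\mc T_{i+1}v)[\nu]=\sum_{\nu'}\mc K_y'\big[\ee^{-\Pf'}S_{\nu\nu'}\big]v[\nu']
\]
when $|y^{(l)}|\leqslant2R$ for $i<l\leqslant k$, and zero otherwise. Now $Q_l'=Q_l$ for $l\geqslant i+6$. By \eqref{eq:P} and Lemma \ref{lem:Q},
\[
\sum_{\nu'}[S_{\nu\nu'}]_1\leqslant\ee^{10C_1R^2}(1+\ee^{-R^2})^n\leqslant2\ee^{10C_1R^2}.
\]
Apply Lemma \ref{lem:basic}, and sum over $\nu\in\mc N_k$ using \eqref{eq:count}.
\end{proof}

\subsection{Computation of the full propagators}

Call the initial noise \emph{regular} if its outcomes $y_j$, and the values of $\xi$ at the $R^2$ Chebyshev nodes of each block, are at most $R$ in modulus. These are centered Gaussian variables of bounded variance, so regularity fails with negligible probability. For regular noise, Bernstein's inequality bounds each polynomial piece of $\xi$ by $R^C$ within complex distance $\ell R^{-4}$ of its block. Put
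\[
N_i=\int_{I_i}\|H_s\|\,\dd t+(\text{number of pieces of $H_s$ in }I_i)+F_i,\qquad F_i=\sum_{j\in\mc J_i\cup\mc J_{i+1}}|(f*y)_j|.
\]
A single $F_i$ may be as large as a power of $T$, because the tail need not be integrable. However, Lemma \ref{lem:tail}(i) gives $\|f*y\|_{\ell^2}\leqslant\frac12\sqrt\gamma\,\|y\|_{\ell^2}$. For regular noise and $y\in\mc Y$, the Cauchy--Schwarz inequality then yields
\begin{equation}\label{eq:Ni}
\sum_{i=1}^nN_i\leqslant R^CN.
\end{equation}

\begin{lemma}\label{lem:window}
Fix a constant $D$. Let the initial noise be regular and let $|y^{(l)}|\leqslant2R$ for $1\leqslant l<i$. There are linear maps $\wt{\mc G}_i[\nu]$, $|\nu|\leqslant6L$, such that
\[
\tn{(\wt{\mc G}_i[\nu]-\mc G_i[\nu])A}\leqslant\ee^{-DR^2}\tn A.
\]
All of them can be applied to a given matrix with $d^3N_i\ee^{CR^{3/2}}$ operations, where $C$ depends on $D$.
\end{lemma}

\begin{proof}
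Let $x_\mu(t)$ be the integral defining $x_\mu$, stopped at time $t$. Expanding $\Kl(t,u)$ in $u$ on each block of $I_i$, we obtain $A_i=\sum_\mu z_\mu$. Here $z_\mu$ is the value at the end of $I_i$ of
\[
z_\mu(t)=\int_{(i-1)R}^t\phi_\mu(t')\,\sigma^\times(t')\,x_\mu(t')\,\dd t'.
\]
The coefficient $\phi_\mu$ is bounded by $C4^{-a}$ on the discs used in Lemma \ref{lem:Q}. Thus $\ins{z_\mu}\leqslant CR\,4^{-a}$.

Give $z_\mu$ the weight of $x_\mu$, and truncate $\exp\sum z_\mu$ at weight $L'$. The remainder has insertion norm at most $2^{-L'}\ee^{CR^2}$. By Lemma \ref{lem:basic}, with $K=0$ and no pointers, the resulting error in $\mc G_i[\nu]$ is at most $\frac12\ee^{-DR^2}$ for some $L'=O(R^2)$.

It remains to compute the moments
\[
Y_{\nu,\nu'}(t)=\int x(t)^\nu z(t)^{\nu'}\exp\Big(-\ii\int_{(i-1)R}^tF\sigma^\times\Big)\dd\Pi_{[(i-1)R,t]}\,A,\qquad|\nu|+|\nu'|\leqslant6L+L'.
\]
Let $W_\mu$ be left or right multiplication by $W_s$, according to whether the sign in $\mu$ is $+$ or $-$. Differentiation gives
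\begin{equation}\label{eq:ode}
\frac{\dd Y_{\nu,\nu'}}{\dd t}=-\ii[H_s+FW_s,Y_{\nu,\nu'}]+\sum_\mu\nu_\mu e_\mu W_\mu Y_{\nu-1_\mu,\nu'}+\sum_\mu\nu_\mu'\phi_\mu\big[W_s,Y_{\nu+1_\mu,\nu'-1_\mu}\big].
\end{equation}
No term raises the total weight, so this system is closed. By \eqref{eq:count} it has $\ee^{CR^{3/2}}$ equations.

Use the maximum of the trace norms of the components as a norm. The first term of \eqref{eq:ode} generates isometries and the other two have norm $O(R^2)$. Hence the solution operators within $I_i$ have norm at most $\ee^{CR^3}$. Consider the intersection of a block with a piece of $H_s$, and put $\Lambda=R^C(1+\|H_s\|+F_i)$. The generator is analytic and bounded by $\Lambda$ within distance $1/\Lambda$ of this interval. The Taylor method of order $R^4$, with steps of length at most $1/(2\Lambda)$, therefore has local error $O(2^{-R^4})$. The coefficients are evaluated to the same accuracy by keeping only the Gaussians centered within distance $R^3$.

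The window requires $R^CN_i$ steps, which is at most $\ee^{CR^2}$ by \eqref{eq:Ni}. The total error in $\mc G_i[\nu]$ from this integration is at most $\ee^{CR^3}2^{-R^4}$, which is less than $\frac12\ee^{-DR^2}$ for large $R$.
\end{proof}

\section{Numerical method}\label{sec:num}

\subsection{Description of the algorithm}

Take $D=C_1+2C_2+1$ in Lemma \ref{lem:window}. Let $\wt{\mc T}_i$ be given by \eqref{eq:T} with $\wt{\mc G}_i$ in place of $\mc G_i$, and let $\wt v_i=\wt{\mc T}_i\cdots\wt{\mc T}_1v_0$.

The outcomes are drawn one at a time. For $j\in\mc J_i$, define $\wt{\mc T}_{i,j}$ like $\wt{\mc T}_i$, but leave the pointers $j'>j$ unread. This means that they are omitted from the vector $y^{(i)}$ and from the sum over $\mc J_i$ in $Q_i$. Put
\[
q_j=\big|\tr(\wt{\mc T}_{i,j}\wt v_{i-1})[0]\big|,
\]
a function of the outcomes up to $y_j$. The algorithm is as follows.
\begin{quote}
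\hrule\smallskip
Compute $k_l$ and draw the initial noise; if it is not regular, return $0$\\
for $i$ from $1$ to $n$\\
\hspace*{15pt}Compute the field \eqref{eq:F} on $I_i$\\
\hspace*{15pt}Apply all $\wt{\mc G}_i[\nu]$ to all components of $\wt v_{i-1}$\\
\hspace*{15pt}for $j\in\mc J_i$ in increasing order\\
\hspace*{30pt}Draw $y_j$ with density proportional to $q_j$, keeping the earlier outcomes fixed\\
\hspace*{15pt}end for\\
\hspace*{15pt}Set $\wt v_i=\wt{\mc T}_i\wt v_{i-1}$\\
end for\\
Return $\hat\rho=\wt v_n[0]\big/\tn{\wt v_n[0]}$
\smallskip\hrule
\end{quote}
If a normalizing factor vanishes, the algorithm returns $0$. In every case $\tn{\hat\rho}\leqslant1$.

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
Fix a regular initial noise.

\emph{Error of the recursion.} By \eqref{eq:P} and Lemma \ref{lem:window},
\[
\|\wt{\mc T}_i-\mc T_i\|\leqslant\delta\,\varphi(y^{(i)}),\qquad\delta=\ee^{-(2C_2+1)R^2}.
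\]
Expand $\wt{\mc T}_n\cdots\wt{\mc T}_1$ in these differences, and integrate over the outcomes starting from the last window. By Lemma \ref{lem:stable}, a term with $r$ differences contributes at most $\ee^{(r+1)C_2R^2}\delta^r$. Hence
\[
\int\|\wt v_n-\mc T_n\cdots\mc T_1v_0\|\,\dd y\leqslant\ee^{C_2R^2}\Big(\big(1+\ee^{C_2R^2}\delta\big)^n-1\Big),
\]
which is negligible. Together with \eqref{eq:trunc} and Lemma \ref{lem:ball}, this shows that
\begin{equation}\label{eq:L1}
\int\tn{\wt v_n[0]-\rho(y)}\,\dd y\quad\text{is negligible.}
\end{equation}

Let $p_j$ be the marginal density of the outcomes up to $y_j$ under $\tr\rho(y)$, where $j\in\mc J_i$. By Lemma \ref{lem:basic}, $p_j$ comes from the model stopped at the end of $I_i$, with the later pointers unread. Leaving pointers unread only removes terms from the bound in Lemma \ref{lem:Q}. The argument for \eqref{eq:L1} therefore applies to this model with the same constants. Thus $\|q_j-p_j\|_{L^1}$ is negligible, uniformly in $j$.

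\emph{Error of the sampling.} In any normed space,
\begin{equation}\label{eq:normalize}
\Big\|\frac q{\|q\|}-\frac p{\|p\|}\Big\|\leqslant\frac{2\|q-p\|}{\|p\|}.
\end{equation}
Consider the hybrid laws in which an initial segment of the outcomes is drawn exactly and the rest are drawn by the algorithm. Two consecutive hybrids differ only in the rule for one outcome $y_j$. Apply \eqref{eq:normalize} in $L^1(\dd y_j)$ and integrate against the exact law of the earlier outcomes. This bounds the $L^1$ distance of the two hybrids by $2\|q_j-p_j\|_{L^1}$. The bound also covers the case in which the algorithm stops. Hence the law of the drawn outcomes is negligibly far from $\tr\rho(y)\,\dd y$.

Since $\tn{\rho(y)}=\tr\rho(y)$, \eqref{eq:normalize} also gives
\[
\Big\|\int\hat\rho(y)\tr\rho(y)\,\dd y-\int\rho(y)\,\dd y\Big\|_{\mathrm{tr}}\leqslant2\int\tn{\wt v_n[0]-\rho(y)}\,\dd y.
\]
Now average over the initial noise. By \eqref{eq:L1} and Lemma \ref{lem:feedback}, $\tn{\mathbb E\hat\rho-\rho_s(T)}$ is negligible. It is at most $\varepsilon$ when $C_0$ is large.

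\emph{Cost.} As a function of $y_j$, the density $q_j$ is supported in a known subinterval of $[-2R,2R]$. There it equals $\varphi(y_j)$ times the modulus of a polynomial of degree at most $L$. By \eqref{eq:count}, this polynomial is found with $d^2\ee^{CR^{3/2}}$ operations on truncated power series.

Replace $\varphi(y_j)$ by a Taylor polynomial of degree $O(R^2)$ with relative error $\ee^{-R^2}$. This changes the law negligibly. We must then sample from the modulus of a polynomial of some degree $k=O(R^2)$ on an interval. The sum of the moduli of its Legendre coefficients is at least its maximum modulus, and at most $(k+1)^2$ times its mean modulus. So rejection sampling with uniform proposals needs $O(R^4)$ trials on average.

The convolution $f*y$ has length $m=O(TR+R^2)$. It can be evaluated, as the outcomes become available, with $O(m\log^2m)$ operations in total \cite{HLS}. Adding the costs in Lemmas \ref{lem:tail}, \ref{lem:noise} and \ref{lem:window}, and using \eqref{eq:count} and \eqref{eq:Ni}, we find that the expected number of operations is at most $d^3N\ee^{CR^{3/2}}$. This is the stated bound.
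\end{proof}

\begin{remark}
Theorem \ref{thm:main} extends to the densities $\omega^{2k}J(\omega)$ with $k\in\mathbb N$ and $J$ as above, given the correlation functions of $J$. This includes the super-Ohmic bath $\alpha\omega^3\ee^{-\omega/\omega_c}$. Apply $(-\partial_t^2)^k$ to $\Bq$, $\Bf$ and $\Bc$, and replace $g$ by $g^{(k)}$. The spectra are multiplied by $\omega^{2k}$ and remain nonnegative. The estimates in \eqref{eq:poisson} and for \eqref{eq:square} hold for complex times within distance one of the real ones, so Cauchy's inequality transfers them to derivatives. The rest of the proof is unchanged.
\end{remark}

\section{Spin-boson model without continuity or positivity}\label{sec:hard}

We now take $d=2$ and $W_s=\lambda\hat\sigma_z$ with $0<\lambda\leqslant1$, and let the spin start in the state $|{\uparrow}\rangle$.

\begin{theorem}\label{thm:hard}
There are spectral densities $J^{\mathrm a}$ and $J^{\mathrm b}$ such that
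\begin{enumerate}
\item[(a)] $J^{\mathrm a}$ satisfies (H1) and (H2) and is smooth on $(0,\infty)\setminus\{1\}$;
\item[(b)] $J^{\mathrm b}$ is H\"older continuous and supported in $[1,2]$.
\end{enumerate}
For each of them and each fixed $\beta\in(0,\infty]$, it is BQP-hard to compute $\tr(\hat\sigma_z\rho_s(T))$ within $1/10$. The input consists of $\lambda$, $H_s$, and a bound for $N$ written in unary.
\end{theorem}

So (H3) cannot be allowed to fail even at one frequency. Moreover, $J^{\mathrm b}+\alpha\omega\ee^{-\omega}$ satisfies (H1)--(H3) for every $\alpha>0$. At positive temperature, an arbitrarily weak Ohmic background therefore turns a BQP-hard bath into one which can be simulated in almost linear time.

That thermal oscillators can carry qubits without cooling is known \cite{LauPlenio,Marshall}, and the transfer of a qubit by two conditional displacements is borrowed from \cite{Hastrup}. The task here is to fit all circuit sizes into one spectral density.

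\begin{proof}
Let $n$ run through $2,2^{25},2^{25^2},\dots$, and let $\psi$ be a smooth probability density supported in $[-1,1]$. Put
\[
J_n(\omega)=a_n\sum_{k=1}^nn^{113}\,\psi\big(n^{113}(\omega-\omega_k)\big),\qquad\omega_k=1+kn^{-100}.
\]
Define $J^{\mathrm a}=\omega\ee^{-\omega}+\sum_nJ_n$ with $a_n=n^{-90}$, and $J^{\mathrm b}=\sum_nJ_n$ with $a_n=n^{-150}$. The peaks have disjoint supports, have finite total mass, and accumulate only at $\omega=1$. In $J^{\mathrm b}$, a peak of width $2n^{-113}$ has height $O(n^{-37})$. So $J^{\mathrm b}$ is H\"older continuous with exponent $1/4$, and (a) and (b) hold.

It is BQP-hard to decide whether the first qubit of a circuit ends with $\langle Z\rangle\geqslant1/3$ or $\langle Z\rangle\leqslant-1/3$. We may assume that the gates are one-qubit gates and $\ee^{-\ii\pi Z\otimes Z/4}$. After padding, there are $n$ qubits and at most $n$ gates, with $n$ a large member of our sequence. We first allow instantaneous rotations of the spin.

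\emph{Step 1: computing with thermal oscillators.} Take $n$ oscillators $(\hat q_k,\hat p_k)$ of frequencies $\omega_k$ in their thermal state, normalized so that $[\hat q_k,\hat p_k]=\ii$ and $\langle\hat q_k^2\rangle=\frac12\coth(\beta\omega_k/2)=O(1)$. Let $\theta=\sqrt\pi/(2n^2)$ and $r=n^4\theta$, so that $\theta r=\pi/4$. We call $\ee^{-\ii\theta\hat\sigma_z\hat q_k}$ and $\ee^{-\ii\theta\hat\sigma_z\hat p_k}$ \emph{elementary gates}. Spin rotations can replace $\hat\sigma_z$ in them by any signed Pauli matrix $\hat\sigma$.

Purify the thermal state, project it onto the set where $|q_k|<r/2$ for all $k$, and normalize. The resulting vector $\Psi$ is within $O(\sqrt n/r)$ of the purification. The vectors $|b\rangle=\ee^{-\ii r\,b\cdot\hat p}\Psi$, $b\in\mathbb Z^n$, have disjoint supports and are orthonormal. On their span, the product $\ee^{-\ii r\hat\sigma_z\hat p_k}$ of $n^4$ elementary gates shifts $b_k$ by $\hat\sigma_z$. The gate $\ee^{-\ii\theta\hat\sigma\hat q_k}$ acts there as $\ee^{-\ii\pi\hat\sigma b_k/4}$, up to an error of norm at most $\theta\|\hat q_k\Psi\|=O(\theta)$.

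Start from $b_k=0$. The shift followed by $\ee^{-\ii\pi\hat\sigma_yb_k/4}$ maps
\[
\big(u_+|{\uparrow}\rangle+u_-|{\downarrow}\rangle\big)|0\rangle\longmapsto\frac{|{\uparrow}\rangle+|{\downarrow}\rangle}{\sqrt2}\,\big(u_+|1\rangle+u_-|{-1}\rangle\big).
\]
This stores a qubit in the oscillator $k$ and resets the spin. The inverse loads the qubit into the spin. One-qubit gates on a loaded qubit are spin rotations, and $\ee^{-\ii\pi\hat\sigma_zb_{k'}/4}$ is the two-qubit gate with the qubit $k'$. We initialize all qubits, run the circuit and load the first qubit. This uses $M=O(n^5)$ elementary gates, and the total error is $O(n\theta+\sqrt n/r)=O(1/n)$.

\emph{Step 2: elementary gates from spin flips.} Divide time into $M$ stages of length $\Theta=2\pi n^{100}$. In the stage $a$, flip the spin at the sign changes of a square wave $w_a(t)$, equal to $\sgn\cos\omega_kt$ or $\sgn\sin\omega_kt$, and undo any net flip at the end. Since $\hat\sigma_z^2=\Id$, for any harmonic bath this stage acts in the interaction picture as $\ee^{-\ii\hat\sigma_zX_a}$ times a scalar phase, where $X_a=\lambda\int w_a(t)W_b(t)\,\dd t$.

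For the discrete density $a_n\sum_k\delta(\omega-\omega_k)$ we have
\[
W_b(t)=\sqrt{2a_n}\sum_k(\hat q_k\cos\omega_kt+\hat p_k\sin\omega_kt).
\]
All frequencies are multiples of $2\pi/\Theta$, and the higher harmonics of $w_a$ exceed $3$. Only the mode $k$ therefore contributes to $X_a$. Choose $\lambda$ so that $2\lambda\sqrt{2a_n}\,\Theta/\pi=\theta$. Then $X_a$ is exactly $\theta\hat q_k$ or $\theta\hat p_k$. Note that $\lambda^2a_n\Theta^2=O(n^{-4})$.

\emph{Step 3: passing to the fixed bath.} The final state of the spin depends on the bath only through the matrix
\[
\Gamma_{aa'}=\lambda^2\iint w_a(t)w_{a'}(u)B(t-u)\,\dd t\,\dd u.
\]
Indeed, it equals $\rho_K$ for a kernel which takes these values on products of unit intervals and vanishes while the spin is rotated. By \eqref{eq:pert}, it suffices to show that each entry changes by $o(M^{-2})$ when the discrete density is replaced by $J^{\mathrm a}$ or $J^{\mathrm b}$. We show that the change is $O(n^{-11})$. It has four sources.
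\begin{itemize}
\item Broadening the discrete density into $J_n$ changes $B(t)$ by $O(na_nn^{-113}(1+|t|))$, and $|t|\leqslant M\Theta=O(n^{105})$. This contributes $O(n^{-11})$.
\item The densities $J_{n'}$ with $n'>n$ have total mass $O(n^{-2225})$, while $\lambda^2\Theta^2=O(n^{146})$.
\item The densities $J_{n'}$ with $n'<n$ are supported in $[1+n^{-4}/2,2]$. The wave $w_a$ changes sign under a shift by $\pi/\omega_k$. Summing a geometric series bounds its Fourier transform by $C/|1+\ee^{\ii\pi\omega/\omega_k}|$, which is $O(n^4)$ for $|\omega|$ in this range. This contributes $O(\lambda^2n^8)=O(n^{-46})$.
\item In case (a), the background $\omega\ee^{-\omega}$ gives a correlation function with bounded spectrum. By Plancherel's theorem it contributes $O(\lambda^2\Theta)=O(n^{-14})$.
\end{itemize}

\emph{Step 4: pulses of finite length.} There are polynomially many rotations. Perform each with a constant Hamiltonian satisfying $\int\|H_s\|\leqslant\pi$, let their total duration be $\delta$, and put $H_s=0$ at all other times. Let $\tau(t)$ be the time spent outside the pulses up to $t$. Instantaneous rotations correspond to the kernel $\tau'(t)\tau'(u)B(\tau(t)-\tau(u))$. Since $B$ is bounded and Lipschitz, this kernel differs from $B(t-u)$ by $O(T^2\delta)$ in $L^1$. By \eqref{eq:pert}, an inverse polynomial $\delta$ makes the resulting error $o(1)$. Rounding $\lambda$, the pulses and the switching times to $O(\log n)$ bits also causes an error $o(1)$.

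The size $N$ is polynomial in $n$, and $\tr(\hat\sigma_z\rho_s(T))$ is within $o(1)$ of the output $\langle Z\rangle$ of the circuit.
\end{proof}

\section{Summary}\label{sec:summary}

For a thermal bath satisfying (H1)--(H3), the reduced dynamics has an estimator of bounded variance whose cost is almost linear in time, at every coupling strength and every positive temperature. The length of the bath memory does not limit the simulation, because thermal noise allows the long part of the memory to be carried by a classical record. Theorem \ref{thm:hard} shows that the conclusion fails without the background or without continuity, unless quantum computation can be simulated efficiently.

The result has limits. The constant in Theorem \ref{thm:main} depends on the bath, and our bound for it deteriorates as the temperature falls or the peaks of $J$ sharpen. We have counted real arithmetic operations and have not implemented the method. Zero temperature, power-law cutoffs, band edges without a background and correlated initial states are not covered, although the quasi-polynomial algorithm of \cite{Trowbridge} treats them for piecewise analytic densities. We do not know whether almost linear cost is possible in those cases, or for fermionic baths, whose odd coupling operators cannot be measured.

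\end{document}
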